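\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{Recurrence in an Adaptive Monotone Environment\\
Strong Once-Reinforcement in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Deterministic increasing conductances with a finite limit cannot make a
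transient walk recurrent. Beffara and Sidoravicius conjectured that the
walk can do so itself: once-reinforced random walk on $\Z^d$, $d\ge3$,
should be recurrent when the reinforcement $\beta$ is large. Its range
is expected to have a limit shape and a radius of order $n^{1/(d+1)}$.

We prove these predictions on $\Z^3$ when the reinforcement grows
subpolynomially with the distance to the origin. The walk is recurrent,
although the initial and the fully reinforced networks are transient.
Its range has the limit shape of exponential first-passage percolation,
and its local time has a conical profile. For constant reinforcement
$\beta$, the shape theorem holds up to a time that grows faster than
every power of $\beta$.

The main step is a bound on the Green function of the trace of the walk,
uniform in time. It rests on the monotonicity of dual energies.
\end{abstract}
\tableofcontents

\section{Introduction and main results}

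We write $|x|$ for the supremum norm on $\Z^3$, $B(x,r)$ for the closed
box of radius $r$ about $x$, and $B_r=B(0,r)$. Fix $\beta\ge1$ and set
\[
 b(r)=\max\bigl\{\beta,\ \exp\bigl((\log_+ r)^{0.99}\bigr)\bigr\}.
\]
For an edge $e=\{x,y\}$, let $b_e=b(|x|\vee|y|)$. We consider the walk
$(X_n)_{n\ge0}$, started at the origin, which chooses an incident edge
with probability proportional to
\[
 c_n(e)=\begin{cases}
 1&\text{if $e$ was crossed during the first $n$ steps},\\
 1/b_e&\text{otherwise}.
 \end{cases}
\]
The choice $b_e\equiv\beta$ would give the once-reinforced random walk
of Davis~\cite{Dav90}. In both cases the conductances are bounded and
non-decreasing in time, but they depend on the trajectory. We write
\[
 \mathcal R_n=\{X_0,\ldots,X_n\},\qquad N_n(x)=\#\{j<n:X_j=x\}.
\]

Let $(\xi_e)$ be independent exponential variables of mean one, and let
$\cT(x)$ be the infimum of $\sum_e\xi_e$ over paths from $0$ to $x$.
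The shape theorem~\cite{Ric73,CD81} provides a norm $\|\cdot\|_*$ on
$\R^3$ such that, almost surely,
\begin{equation}\label{eq:fpp}
 \max_{x\in B_R}\bigl|\cT(x)-\|x\|_*\bigr|=o(R).
\end{equation}
Let $\cB$ be its unit ball, of volume $|\cB|$, and define $r_n$ by
\[
 \tfrac32|\cB|\,b(r_n)\,r_n^4=n .
\]

\begin{theorem}[Recurrence and shape]\label{thm:main}
For every $\eps>0$ there is $r(\eps)<\infty$ such that the following
holds for every $\beta\ge1$. With probability at least $1-\eps$, for all
$n$ with $r_n\ge r(\eps)$,
\begin{gather}
 (1-\eps)r_n\cB\cap\Z^3\subseteq\mathcal R_n\subseteq(1+\eps)r_n\cB,
 \label{eq:shape}\\
 \sup_{x\in\Z^3}\bigl|N_n(x)-6b(r_n)(r_n-\|x\|_*)_+\bigr|
 \le\eps\, b(r_n)r_n.\label{eq:profile}
\end{gather}
In particular, for every $\beta\ge1$, almost surely every vertex of
$\Z^3$ is visited infinitely often.
\end{theorem}

\subsection{Constant reinforcement}

Since $r(\eps)$ does not depend on $\beta$, the theorem also describes
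the classical walk.

\begin{corollary}[Once-reinforced random walk]\label{cor:fixed}
For every $\eps>0$ there is $C(\eps)<\infty$ with the following property.
Consider once-reinforced random walk on $\Z^3$ with constant
reinforcement $\beta\ge3$, and put $r_n=(2n/(3|\cB|\beta))^{1/4}$.
With probability at least $1-\eps$, the estimates~\eqref{eq:shape}
and~\eqref{eq:profile}, with $b\equiv\beta$, hold for all $n$ such that
\[
 C(\eps)\beta\le n\le\exp\bigl((\log\beta)^{1.01}\bigr).
\]
\end{corollary}

Recurrence for constant $\beta$ would require control at all times.
We do not prove this, and that conjecture remains open.

\subsection{The Green function of the trace}

The \emph{trace} is the graph of visited vertices and crossed edges,
with unit conductances. The following theorem says that its Green
function is never much larger than that of $\Z^3$. This excludes, for
example, long thin tubes and large parts attached by narrow necks.
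For integers $R_0<R$, we use the notation
\begin{equation}\label{eq:notation}
 h=\lceil\log R\rceil,\qquad b_-=b(R_0),\qquad b_+=b(5R),\qquad
 H=h^{10}b_+/b_- .
\end{equation}

\begin{theorem}[Green function]\label{thm:green}
There are absolute constants $\gamma_0,C_0>0$ such that the following
holds for all sufficiently large $R$. Let $0<\gamma\le\gamma_0$ and
assume that
\[
 b_-\ge R^{C_0\gamma},\qquad HR/R_0\le R^{\gamma^6}.
\]
With probability at least $1-R^{-3}$, the Green function $g$ of the
trace, killed outside $B_R\setminus B_{R_0}$, satisfies at all times
\[
 g(x,y)\le\kappa(|x-y|),\qquad\text{where }
 \kappa(r)=R^\gamma(1+r)^{\gamma-1}.
\]
\end{theorem}

The proof considers the first time at which this bound fails. Until
then, local times are close to time integrals of harmonic functions on
the trace. The failure produces a long set of nearly minimal capacity.
The local time spent in building this set must spread through it and
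thicken it. We iterate the thickening until it contradicts the small
capacity. Dimension three enters through the fact that a path of
diameter $r$ has almost the capacity of a ball of radius $r$.

\subsection{Historical comments}

Amir, Benjamini, Gurel-Gurevich and Kozma~\cite{ABGK20}, and Dembo,
Huang and Sidoravicius~\cite{DHS14}, asked when a monotone environment
preserves the type of a walk. Li and Park~\cite{LP26} answered the
question for deterministic increasing conductances.
Moumeni~\cite{Mou26} gave a second proof, in which changes of a
potential are paid for by decreases of a dual energy. That principle is
our starting point, and it underlies Lemma~\ref{lem:insertions} and
Proposition~\ref{prop:thick}.

The phase transition for once-reinforced random walk was conjectured
by Beffara~\cite{Bef11} and Sidoravicius; see~\cite[Section~2]{Koz12}.
Transience for weak reinforcement was proved by Elboim and
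Kozma~\cite{EK26} in dimensions $d\ge6$. Recurrence for strong
reinforcement is known on trees of polynomial growth~\cite{KS18,CKS20}
and on products of $\Z$ with a finite graph~\cite{Ver02,KSS18}. The last
two papers use the observation that, for large $\beta$, nearby exit
edges of the trace are almost equally likely. This is the reason to
expect first-passage percolation. Their estimate compares edges at
distance small with respect to $\beta$, whereas the radius in
Corollary~\ref{cor:fixed} exceeds every power of $\beta$.

Bou-Rabee and Peres~\cite{BP26} proved the lower bound
$\mathbb E|\mathcal R_n|\ge c(n/\beta)^{d/(d+1)}$, improving a result of
Collevecchio and Tarr\`es~\cite{CT25}. They evaluate a potential of a
growing set along the walk and sum the costs of the insertions by
Cauchy--Schwarz. Section~\ref{sec:compare} follows the same plan with
different potentials. Shape theorems are also known for walks with a
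prescribed drift towards the origin~\cite{Ngu26,BNPS26,Sin26} and for
averaged continuum growth models~\cite{DGHS21}.

Section~\ref{sec:examples} contains the consequences of
Theorem~\ref{thm:main}. Section~\ref{sec:local} compares local times
with harmonic functions, and Section~\ref{sec:thick} establishes the
thickening step. Theorems~\ref{thm:green} and~\ref{thm:main} are proved
in Sections~\ref{sec:green} and~\ref{sec:shape}.

\section{Examples and consequences}\label{sec:examples}

\subsection{Recurrence between two transient networks}

The lattice $\Z^3$ carries a unit flow to infinity of size $O(r^{-2})$
at distance $r$. Its energy for the conductances $c_0$ is at most
$C\sum_r b(r)r^{-2}<\infty$. So the initial network is transient, and by
\cite{LP26,Mou26} every deterministic increasing schedule between $c_0$
and the unit conductances gives a transient walk. The recurrence in
Theorem~\ref{thm:main} is therefore caused by adaptivity.

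\subsection{The exponents for constant reinforcement}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
We have $b(r)=\beta$ when $\log r\le(\log\beta)^{1.01}$. The two walks,
and the two definitions of $r_n$, thus agree for the stated values of
$n$. Choose $C(\eps)$ so that $r_n\ge r(\eps)$.
\end{proof}

In this range of times, $|\mathcal R_n|$ is close to
$|\cB|^{1/4}(2n/3\beta)^{3/4}$, which matches the order of the lower
bound in~\cite{BP26}. The number of visits to the origin is close to
$6\beta r_n$.

\section{Local times and frozen networks}\label{sec:local}

Throughout, $R$ is large and $c,C$ are absolute constants. We use the
standard Green function, Harnack and difference estimates on
$\Z^3$~\cite[Chapters~4 and~6]{LL10}.

\subsection{Continuous time and filled boxes}

From now on $(X_t)$ jumps across a crossed edge at rate one and across
an uncrossed edge $e$ at rate $1/b_e$. Its jump chain is the walk of the
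introduction. Let $L_t(x)$ be the time spent at $x$ up to time $t$.
We construct the process so that $e=\{x,y\}$ is first crossed when
$L_t(x)+L_t(y)$ reaches $b_e\xi_e$.

Let $G_t=(\Omega_t,E_t)$ be the trace and $t_x$ the time of the first
visit to $x$. The \emph{parent} of $x\ne0$ is the vertex from which it
is first reached. A \emph{lineage} is a path $(x_0,\ldots,x_m)$ in which
each vertex is the parent of the next. Its \emph{base} is $x_0$.
By union bounds, for some $c_0>0$, with probability at least $1-R^{-5}$,
\begin{equation}\label{eq:weights}
 \xi_e\le10h\ \text{ in }B_{5R},\qquad
 \sum_{e\in\Gamma}\xi_e\ge c_0m
\end{equation}
for all self-avoiding paths $\Gamma$ in $B_R$ with $m\ge h$ edges.

A box is \emph{filled} when all edges meeting it have been crossed.

\begin{lemma}[Filling]\label{lem:fill}
With probability at least $1-R^{-4}$, the following holds for all
$t\ge0$, $y\in B_{2R}$ and integers $1\le r\le R$. There is a
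nonnegative function $\Pi$, harmonic on $B(y,2r)$ for the full lattice,
such that
\begin{equation}\label{eq:fill}
 |L_t(x)-\Pi(x)|\le L_t(x)/h+Cb_+hr,\qquad x\in B(y,r).
\end{equation}
Moreover, if $L_t(y)\ge b_+h^2r$, then $B(y,r)$ is filled at time $t$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the harmonic extension of $L_t$ from outside $B(y,2r)$.
Let $\phi\le C$ be the lattice Green function of this box with pole $x$.
Then $\int_0^t\Delta\phi(X_s)\,ds=\Pi(x)-L_t(x)$. At distance at least
$\rho$ from $x$ we have $\phi\le C/\rho$, so the energy of $\phi$ there
is at most $C/\rho$. Cauchy--Schwarz on dyadic annuli gives
$\sum_e|\nabla_e\phi|\le Cr$.

Let $\mathcal L_s$ be the generator of the walk. The time spent next to
$e$ before it is crossed is at most $b_e\xi_e$. By~\eqref{eq:weights},
\[
 \int_0^\infty|\mathcal L_s\phi-\Delta\phi|(X_s)\,ds\le Cb_+hr .
\]
For $\theta=\pm c/h$, the process
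\[
 \frac{1+\theta\phi(X_t)}{1+\theta\phi(X_0)}
 \exp\Bigl(-\int_0^t
 \frac{\theta\mathcal L_s\phi}{1+\theta\phi}(X_s)\,ds\Bigr)
\]
is a positive martingale. It exceeds $e^{20h}$ with probability at most
$R^{-20}$. A union bound over $x,y,r$ gives~\eqref{eq:fill}.

By the Harnack inequality, $L_t(x)\ge cL_t(y)-Cb_+hr$ on $B(y,r)$.
If $L_t(y)\ge b_+h^2r$, this exceeds $10hb_+$, and every edge at $x$ has
been crossed.
\end{proof}

Call $x$ \emph{$r$-deep} if $B(x,100r)$ is filled. For $y\in B_{2R}$ and
$r\le R/200$,
\begin{equation}\label{eq:deep}
 L_t(y)\ge b_-Hr\quad\Longrightarrow\quad
 \text{every vertex of $B(y,100r)$ is $r$-deep.}
\end{equation}
Write $\cE_t(f)=\sum_{e\in E_t}(\nabla_ef)^2$, and $\cE_t(f;B)$ for the
sum over the edges inside $B$.

A probability measure $\nu$ is \emph{$r$-spread} if
$\nu(B(z,\rho))\le3(1+\rho)/r$ for all $z,\rho$. Examples are the uniform
measures on $B(x,r-1)$ and on a straight segment of $r$ points. Another
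is an \emph{$r$-piece at $x$}: the uniform measure on the vertices at
which some path of the trace from $x$ first reaches the distances
$0,\ldots,r-1$ from $x$.

\begin{lemma}[Averages along a deep path]\label{lem:tube}
Let $\Gamma$ be a path in $B(p,m')$ whose vertices are $r'$-deep at time
$t$, where $r\le r'\le R$ and $100r'\le m'$. Let $\nu,\nu'$ be
$r$-spread, each supported within distance $50r'$ of one vertex of
$\Gamma$. Then
\[
 |\nu(f)-\nu'(f)|^2\le h^2(m'/r')^6\,\cE_t(f;B(p,2m'))/r .
\]
\end{lemma}

\begin{proof}
Suppose first that both measures are on $B(x,50r')$. Subtract from $f$
its mean on $B(x,100r')$ and multiply by a cutoff. By the Poincar\'e
inequality, the product has energy at most $C\cE_t(f;B(x,100r'))$.
An $r$-spread measure has Green energy at most $Ch/r$ in $\Z^3$. Hence
$|\nu(f)-\nu'(f)|^2\le Ch\,\cE_t(f;B(x,100r'))/r$.

In general, join the two vertices by a shortest sequence of vertices of
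$\Gamma$ with steps at most $10r'$. It has at most $C(m'/r')^3$ terms,
and we sum along it.
\end{proof}

\subsection{Potentials and dual energies}

Let $D$ be finite with $0\notin D$. Let $g_t$ be the Green function of
the combinatorial Laplacian of $G_t$, vanishing outside $D$. For a
signed measure $\nu$ on $\Omega_t$, its dual energy is
\[
 I_t(\nu)=\nu(g_t\nu)=\sup_{f|_{D^c}=0}\{2\nu(f)-\cE_t(f)\}.
\]
It is non-increasing in time. For $f$ vanishing outside $D$ and
$t\le t'$,
\begin{equation}\label{eq:dual}
 \nu(f)^2\le I_t(\nu)\cE_t(f),\qquad
 \cE_t(g_t\nu-g_{t'}\nu)\le I_t(\nu)-I_{t'}(\nu).
\end{equation}
The second inequality follows by expanding the square and using
$\cE_t\le\cE_{t'}$.

We use two consequences of the maximum principle. First, from any
vertex there is a path along which a harmonic function stays at least
its initial value, until the path leaves the region of harmonicity.
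Second, if $v\ge0$ is harmonic in $D$ and $\nu\ge0$, then
\begin{equation}\label{eq:dom}
 v\ge\theta\text{ on }\supp\nu,\quad g_t\nu\le A
 \quad\Longrightarrow\quad v\ge\theta\,g_t\nu/A .
\end{equation}
We also use the identity
\begin{equation}\label{eq:cacc}
 \cE_t(w\chi)=\cE_t(w,w\chi^2)
 +\sum_{\{x,y\}\in E_t}w(x)w(y)(\chi(x)-\chi(y))^2 .
\end{equation}

Fix $Q\in[h^4,R]$. Say that $D$ is \emph{regular up to $t$} if
$g_s(x,y)\le Q/(1+|x-y|)$ for all $s\le t$ and all $x,y$. In that case
an $r$-spread measure has $I_t\le CQh/r$.

Suppose that $D$ is regular, that $w$ is harmonic on $D\cap B(x,\rho)$,
and that $w=0$ on $B(x,\rho)\setminus D$. Then
\begin{equation}\label{eq:mean}
 w(x)^2\le CQh\rho^{-3}\sum_{y\in\Omega_t\cap B(x,\rho)}w(y)^2 .
\end{equation}
Indeed, assume $w(x)>0$ and take a $\lceil\rho/2\rceil$-piece at $x$ on
which $w\ge w(x)$. Apply~\eqref{eq:dual} and~\eqref{eq:cacc} with a
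cutoff $\chi$ equal to one on this piece.

Consider now the first crossing of an edge $f$ from $y$ to $z$. Let $g$
and $g'$ be the Green functions before and after it. If $z$ is a new
vertex of $D$, then $g'=g$ on old vertices,
$g'(\cdot,z)=g(\cdot,y)$ there, and $g'(z,z)=g(y,y)+1$. In this case
put $w_f=0$. Otherwise the Laplacian changes by a matrix of rank one,
and
\begin{equation}\label{eq:rank}
 g'=g-\frac{w_f\otimes w_f}{1+\varrho_f},\qquad
 w_f=g(\cdot,y)-g(\cdot,z),\qquad \varrho_f=w_f(y)-w_f(z).
\end{equation}
Here $w_f$ is zero at vertices not yet visited, and
$w_f(z)\le w_f\le w_f(y)$ by the maximum principle. In particular
$|w_f|\le\varrho_f$. In both cases, for every old vertex $x$,
\begin{equation}\label{eq:jump}
 |g'(x,z)-g(x,y)|\le|w_f(x)| .
\end{equation}

\subsection{Comparison along a path}\label{sec:compare}

In this subsection $D$ lies in a box of radius $k$, with $1\le k\le R^2$.

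\begin{lemma}[Cost of the insertions]\label{lem:insertions}
Suppose that $D$ is regular up to $t$. For every lattice path $\Gamma$
with $m$ steps,
\[
 \sum_{f\in E_t}\max_{x\in\Gamma}|w_f(x)|\le Ch^3Q^2(m+k).
\]
\end{lemma}

\begin{proof}
Let $x_f$ attain the maximum. Edges within distance $8h$ of $x_f$
contribute at most $Ch^3Q(m+1)$. For $\rho=2^ih\le k$, cut $\Gamma$ into
at most $1+m/\rho$ parts of at most $\rho$ steps. Fix a part, starting
at $z$. Let $F$ be the set of edges $f$ for which $x_f$ is in this part
and at distance in $(8\rho,16\rho]$ from $f$. Then $|F|\le C\rho^3$, and
each $w_f$ is harmonic on $D\cap B(z,7\rho)$.

For $0\le j\le h$, put
\[
 \rho_j=2\rho+j\rho/h,\qquad
 S_j(f)=\sum_{y\in B(z,\rho_j)}w_f(y)^2,\qquad
 U_j=\sum_{f\in F}S_j(f).
\]
Fix $j<h$. Let $\chi$ decrease linearly from one to zero between the
radii $\rho_j$ and $\rho_{j+1}$, and let $\Phi$ be the squared
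Hilbert--Schmidt norm of $\chi g\chi$. A new vertex in $B(z,3\rho)$
increases $\Phi$ by at most $CQ^2\rho$. The total increase is therefore
at most $CQ^2\rho^4$. An update~\eqref{eq:rank} decreases $\Phi$ by at
least $I(\chi^2w_f)/(1+\varrho_f)$. For $f\in F$, apply~\eqref{eq:dual}
to the function $\chi w_f$ and use~\eqref{eq:cacc}. This gives
\[
 I(\chi^2w_f)\ge c\,(\rho/h)^2S_j(f)^2/S_{j+1}(f).
\]
Since $\varrho_f\le2Q$, it follows that
$\sum_{f\in F}S_j(f)^2/S_{j+1}(f)\le CQ^3h^2\rho^2$. By Cauchy--Schwarz,
$U_j^2\le CQ^3h^2\rho^2\,U_{j+1}$. Iterating from the crude bound
$U_h\le R^{20}$ yields $U_0\le CQ^3h^2\rho^2$.

By~\eqref{eq:mean}, $\sum_Fw_f(x_f)^2\le CQ^4h^3/\rho$. Hence
$\sum_F|w_f(x_f)|\le CQ^2h^{3/2}\rho$. Sum over the parts and over $\rho$.
\end{proof}

Let $v_t(x)$ be the probability that simple random walk on the frozen
graph $G_t$, started at $x$, first meets $D^c$ at the vertex $X_t$. This
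function is nonnegative and harmonic in $D$. It vanishes when $X_t\in D$.

For a lattice path $\Gamma=(x_0,\ldots,x_m)$, let
$s_j=\max_{i\le j}t_{x_i}$ and $s_{m+1}=\infty$. Its \emph{tip} is
$x(t)=x_j$ for $s_j\le t<s_{j+1}$. Define
\[
 \cA_t=\int_{s_0}^t\1_{\{X_s=x(s)\}}\,ds,\qquad
 \cA_t^*=\int_{s_0}^tv_s(x(s))\,ds .
\]
For the path reduced to $x$ we have $\cA_t=L_t(x)$, and we write
$L_t^*(x)$ for $\cA_t^*$. The construction of the process gives
\begin{equation}\label{eq:drive}
 \cA_{s_m}\le\sum_{e\in\Gamma}b_e\xi_e,
 \qquad\text{with equality for a lineage.}
\end{equation}

\begin{proposition}[Comparison with the frozen trace]\label{prop:clock}
With probability at least $1-R^{-15}$, for every path in $B_R$ with
$m\ge0$ steps and every $t\ge s_0$ up to which $D$ is regular,
\begin{equation}\label{eq:clock}
 |\cA_t-\cA_t^*|\le2\cA_t/h+Q^3(m+k).
\end{equation}
\end{proposition}

\begin{proof}
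Fix the path and put $\phi_t=g_t(x(t),X_t)\in[0,Q]$. Jumps along edges
already crossed give $\phi_t$ the drift $v_t(x(t))-\1_{\{X_t=x(t)\}}$.
For $\theta=\pm1/(hQ)$, consider
\[
 M_t=\prod_{s_0<s\le t}\frac{1+\theta\phi_s}{1+\theta\phi_{s-}}\;
 \exp\Bigl(\theta\int_{s_0}^t
 \frac{\1_{\{X_s=x(s)\}}-v_s(x(s))}{1+\theta\phi_s}\,ds\Bigr),
\]
where the product runs over those jumps only. Stopped when regularity
fails, this is a positive local martingale started at one. There are at
most $CR^36^m$ paths with $m$ steps. So, with the stated probability,
$\log M_t\le2m+20h$ for all paths, both signs and all $t$.

Let $J$ be the sum of $|\phi_s-\phi_{s-}|$ over first crossings. The
logarithm of the product has absolute value at most $2|\theta|(Q+J)$.
Also $\phi_s=0$ whenever $v_s\ne0$. The two signs therefore give
\[
 |\cA_t-\cA_t^*|\le2\cA_t/h+hQ(2m+20h)+2(Q+J).
\]
The tip moves at most $m$ times, each time at a first crossing, and
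these times contribute at most $Qm$ to $J$. The remaining terms are
bounded by~\eqref{eq:jump} and Lemma~\ref{lem:insertions}.
\end{proof}

\section{Thickening of lineages}\label{sec:thick}

In this section and the next we assume the hypotheses of
Theorem~\ref{thm:green}. We put $D_0=B_R\setminus B_{R_0}$ and
$Q=R^{3\gamma}$. We work on the event that~\eqref{eq:weights} and
Lemma~\ref{lem:fill} hold, and that Proposition~\ref{prop:clock} holds
for every domain
\[
 D=D_0\cap B(z,k),\qquad z\in B_R,\quad 1\le k\le R^2 .
\]
This event has probability at least $1-R^{-3}$. The rest of the argument
is deterministic.

We fix a time $T$ up to which the Green function of $D_0$ is at most
$C\kappa(|x-y|)$. The same bound then holds in each domain $D$ above,
so these domains are regular up to $T$. An $r$-spread measure has
potential at most $Ch\kappa(r)$.

\subsection{Propagation along one path}

\begin{lemma}\label{lem:wave}
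Let $t_1\le t_2$, $\delta>0$, $r\le r'\le R_0/200$ and $100r'\le m'$.
Let $u$ and $u'$ be functions on $\Omega_{t_2}$ and $\Omega_{t_1}$
vanishing outside $D_0$. Let $\Gamma\subset B(p,m')$ be a path of
$G_{t_1}$ starting at $x_0\in D_0$, and let $\nu_0$ be an $r$-spread
measure on $\Omega_{t_1}\cap B(x_0,r')$. Assume that
\begin{enumerate}[label=(\roman*),nosep]
\item $u'(y)\ge\delta$ implies $L_{t_2}(y)\ge b_-Hr'$;
\item $\nu(|u-u'|)\le\delta$ for $\nu=\nu_0$ and for every $r'$-piece of
$G_{t_1}$ at a vertex of $\Gamma$;
\item $\nu_0(u)\ge3\delta$ and
$h^2(m'/r')^6\cE_{t_2}(u;B(p,2m'))\le\delta^2r$.
\end{enumerate}
Then some $y\in\supp\nu_0$ has $L_{t_2}(y)\ge b_-Hr'$. Every
$x\in\Gamma$ is $r'$-deep at time $t_2$, and $\nu(u)\ge2\delta$ for every
$r$-spread measure $\nu$ on $B(x,50r')$.
\end{lemma}

\begin{proof}
Since $\nu_0(u')\ge\delta$, the vertex $y$ exists, and $x_0$ is deep
by~\eqref{eq:deep}. Suppose that the vertices preceding $x$ are deep.
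There is an $r'$-piece $\nu$ at $x$, since $G_{t_1}$ has diameter at
least $R_0$. Lemma~\ref{lem:tube} and~(iii) give $\nu(u)\ge2\delta$.
Thus $\nu(u')\ge\delta$, and $x$ is deep by~(i) and~\eqref{eq:deep}.
The last assertion is Lemma~\ref{lem:tube} again.
\end{proof}

\subsection{A family of lineages in a set of small capacity}

Let $s\in\{1,3\}$ and $a=s-1+\gamma$. Let $Y\ge H$ and
$Z\ge Y^{C_1(1+1/a)^2}$, where $C_1$ is a large absolute constant.
Consider integers $r\le r'\le m\le m'\le k$ satisfying
\begin{gather}
 r'\le m/Z,\qquad r'\le R_0/200,\qquad 2Q^3k\le b_-r',\label{eq:c1}\\
 (k/r)^{1-\gamma}(m/k)^s+(k/r')^{1-\gamma}(m'/k)^s\le1/Z,\label{eq:c2}\\
 (m'/r')^6\,(k/r)\,(m'/k)^s\le R^\gamma/Z .\label{eq:c3}
\end{gather}

\begin{proposition}[Thickening]\label{prop:thick}
Let $D=D_0\cap B(z,k)$ and $S\subseteq D\cap\Omega_T$. Let $\pi$ be a
probability measure, with atoms at least $R^{-10}$, on lineages of $G_T$
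with $m$ steps. Write $p$ for the base of a lineage. Assume that
\begin{enumerate}[label=(\alph*),nosep]
\item some function equal to one on $S$ and zero outside $D$ has energy
at most $Y/\kappa(k)$ in $G_T$;
\item every vertex of $\Omega_T$ at distance less than $r$ from a
lineage in $\supp\pi$ belongs to $S$;
\item $\pi(p\in B(x,\rho))\le Y(\rho/k)^s$ for all $x$ and all $\rho\ge m$.
\end{enumerate}
Then some lineage in $\supp\pi$ has the following two properties. Its
base $p$ and the successive ancestors of $p$, as long as they stay in
$B(p,m')$, are $r'$-deep at time $T$. Some vertex $y$ within distance
$r$ of the lineage has $L_T(y)\ge b_-Hr'$.
\end{proposition}

\begin{proof}
Put $A=Y^2\kappa(k)$. By~(a) and~\eqref{eq:dual}, every positive measure
$\nu$ on $S\cap\Omega_t$, of mass $|\nu|$, satisfies
\begin{equation}\label{eq:lower}
 I_t(\nu)\ge AY^{-3}|\nu|^2,\qquad t\le T .
\end{equation}

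\emph{Step 1: potentials.}
Assign to each lineage an $r$-piece at one of its vertices, or an
$r'$-piece at a vertex of $B(p,m')$, or the zero measure. Let $\alpha$
be the $\pi$-average of these measures. We claim that, for $\rho\le k$,
\begin{equation}\label{eq:potential}
 g_t\alpha\le A,\qquad
 \sum_{|y-x|\le\rho}g_t(x,y)\alpha(y)\le A\bigl((\rho/k)^a+1/Z\bigr).
\end{equation}
Pieces of the first kind with $|p-x|\le4m$ contribute at most
$CY(m/k)^sh\kappa(r)$. Pieces of the second kind with $|p-x|\le4m'$
contribute at most $CY(m'/k)^sh\kappa(r')$. Both terms are controlled
by~\eqref{eq:c2}. The remaining pieces with $|p-x|$ of order $\ell$
contribute at most
$CY(\ell/k)^s\kappa(\ell)\le CY\kappa(k)(\ell/k)^a$. Summing over dyadic
$\ell$ proves the claim, which extends to mixtures of such measures.

Consequently, for $2/Z\le\eta\le1$, we can split $g_t$ according to
distance into two symmetric nonnegative kernels. The near kernel has
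$\alpha$-integral at most $\eta A$. The far kernel is bounded by
$A\,\mathsf B(\eta)$, where $\mathsf B(\eta)=(2/\eta)^{1/a}$.

\emph{Step 2: a measure created by the growth.}
By~\eqref{eq:weights}, \eqref{eq:drive}, \eqref{eq:clock}
and~\eqref{eq:c1}, each lineage has $\cA^*_{s_m}\ge b_-m/h$. Call it
\emph{active} from $s_0$ until $\cA^*$ reaches this value. At time $t$,
choose $\theta_t>0$ to maximize
\[
 \theta\,\pi\bigl(\text{active},\ v_t(x(t))\ge\theta\bigr).
\]
By the bound on the atoms, the maximum is at least $c/h$ times the
$\pi$-integral of $v_t(x(t))$ over the active lineages.

For each active lineage with $v_t(x(t))\ge\theta_t$, choose an $r$-piece
of $G_t$ at its tip on which $v_t\ge\theta_t$. Such a piece exists and
lies in $S$, by the maximum principle and~(b). Let $\alpha_t$ be the sum
of these pieces with weights $\pi$, and set
\[
 \mu_t=\frac{h}{b_-m}\int_0^t\theta_{t'}\alpha_{t'}\,dt' .
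\]
Each lineage contributes at most its $\pi$-weight to $\mu_T$. Thus
$\mu_T$ satisfies~\eqref{eq:potential}, and $c/h\le|\mu_T|\le1$. Below,
all averages over time are taken with respect to $d|\mu_t|$.

Since dual energies decrease,
$I_T(\mu_T)\le2\int_0^T\mu_t(g_t\,d\mu_t)$. By~\eqref{eq:lower}, the
average of $\mu_t(g_t\alpha_t)/|\alpha_t|$ is at least $4AY^{-4}$. Let
\[
 W_t=\{g_t\alpha_t\ge AY^{-4}|\alpha_t|\}.
\]
Splitting the kernel at $\eta=Y^{-4}$ gives
\[
 \mu_t(g_t\alpha_t)/|\alpha_t|
 \le2AY^{-4}+A\,\mathsf B(Y^{-4})\,\mu_t(W_t).
\]
Hence $\mu_t(W_t)$ has average at least $2w$, where
$w=Y^{-4}/\mathsf B(Y^{-4})$. Divide time into $\lceil1/w\rceil$
intervals of equal mass. On one of them, starting at $t_0$, the average
of $\mu(W_t)$ is at least $w$, where $\mu=\mu_{t_0}$. We now consider
only this interval. Applying~\eqref{eq:dom} first to $\alpha_t$ and then
to $\1_{W_t}\mu$, we obtain
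\begin{equation}\label{eq:twice}
 v_t\ge\theta_t|\alpha_t|\,Y^{-4}\,g_t(\1_{W_t}\mu)/A .
\end{equation}

\emph{Step 3: a window in which the potentials hardly change.}
Put $\delta=w^2/(24Y^3)$ and $\eta=\delta^3/2$. The operators
$\cG_tf=g_t(f\mu)/A$ on $L^2(\mu)$ are positive semidefinite, decrease
with $t$, and have norm at most one. Divide the interval into
$N=\lceil4\mathsf B(\eta)^2/(w\eta^3)\rceil$ windows of equal mass.

Suppose that the decrease of $\cG$ has norm greater than $2\eta$ in $q$
windows. Let $f_1,\ldots,f_q$ be unit top eigenvectors of these
decreases. Then $M=2\eta\sum_if_i\otimes f_i$ satisfies
$M\le\cG_{t_0}$. The near part of $\cG_{t_0}$ has norm at most $\eta$,
and the far part has Hilbert--Schmidt norm at most $\mathsf B(\eta)$.
Therefore
\[
 4\eta^2q\le\operatorname{Tr}(\cG_{t_0}M)
 \le2\eta^2q+\mathsf B(\eta)\sqrt{2\eta q},
\]
and so $q\le\mathsf B(\eta)^2/\eta^3\le wN/4$. On the other hand,
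$\mu(W_t)$ has average at least $w/2$ in at least $wN/2$ windows. We can
thus choose one of the latter, $[t_1,t_2]$, with
$\|\cG_{t_1}-\cG_{t_2}\|\le\delta^3$.

Let $u$ and $u'$ be the averages over this window of
$g_{t_2}(\1_{W_t}\mu)/A$ and $g_t(\1_{W_t}\mu)/A$, respectively.
By~\eqref{eq:dual} and~\eqref{eq:lower},
\begin{equation}\label{eq:u}
 0\le u\le1,\qquad \mu(u)\ge6\delta,\qquad \cE_{t_2}(u)\le1/A,\qquad
 \cE_{t_1}(u-u')\le\delta^3/A .
\end{equation}
Each of $1/w$, $1/\eta$ and $N$ is at most $Y^{C(1+1/a)^2}$. We choose
$C_1$ so that $Z$ dominates the fixed powers of these quantities that
occur in this proof. Integrating~\eqref{eq:twice} gives
\[
 L^*_{t_2}(y)\ge\frac{c\,b_-m\,w}{h^2Y^4N}\,u'(y),\qquad y\in\Omega_{t_1}.
\]
With~\eqref{eq:clock} and~\eqref{eq:c1}, this is assumption~(i) of
Lemma~\ref{lem:wave}.

\emph{Step 4: choice of a lineage.}
The measure $\mu$ is a mixture of $r$-pieces of $G_{t_1}$. By
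\eqref{eq:u}, lineages of total weight at least $3\delta$ contribute a
piece $\nu_0$ with $\nu_0(u)\ge3\delta$.

Call a lineage exceptional if one of the pieces of $G_{t_1}$ allowed for
it in Step~1 has $\nu(|u-u'|)>\delta$. Let $\lambda$ be the weight of
these lineages. Choose one such piece for each and form $\alpha$ as in
Step~1. Then
\[
 \delta^2\lambda^2\le I_{t_1}(\alpha)\,\cE_{t_1}(u-u')\le\lambda\delta^3,
\]
so $\lambda\le\delta$. By~(c) and Markov's inequality, outside a further
set of weight $\delta$,
\[
 \cE_{t_2}(u;B(p,2m'))\le Y(2m'/k)^s/(A\delta).
\]
Since $1/A\le2kR^{-\gamma}$, this and~\eqref{eq:c3} give the energy
bound in assumption~(iii).

Some lineage therefore contributes a piece $\nu_0$ as above and avoids
both exceptional sets. Apply Lemma~\ref{lem:wave} to the path which
starts at the vertex where $\nu_0$ was created and follows its ancestors.
\end{proof}

\section{The bound on the Green function}\label{sec:green}

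We prove Theorem~\ref{thm:green} by contradiction. The constants $C_0$
and $\gamma_0$ are chosen after $C_1$.

\subsection{The first failure}

Let $T$ be the first time at which $g_T(x_*,y_*)>\kappa(|x_*-y_*|)$ for
some pair, where $g$ is the Green function of $D_0$. At time $T$ we
still have $g_T(x,y)\le C\kappa(|x-y|)$ for all pairs. This is clear if
a new vertex of $D_0$ was added. An update~\eqref{eq:rank} adds at most
$|w_f(x)|\wedge|w_f(y)|$, and one of $x,y$ is at distance at least
$(|x-y|-1)/2$ from $f$. Thus Section~\ref{sec:thick} applies.

Set $n=1+|x_*-y_*|$ and
\[
 \psi=\min\{1,\,2g_T(x_*,\cdot)/\kappa(n)\}.
\]
Then $\psi$ is superharmonic in $D_0$ and
$\cE_T(\psi)\le2/\kappa(n)\le4nR^{-\gamma}$. There is a path $\Gamma_*$
from $y_*$ to $x_*$ on which $g_T(x_*,\cdot)\ge\kappa(n)$.

Suppose that $x$ is $r$-deep, that $r\le R_0$, and that
$\nu(\psi)\ge1/2$ for all $r$-spread measures on $B(x,50r)$. Then
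$B(x,30r)\subset D_0$, since each point of $D_0^c$ lies on a straight
segment of $r$ points of $D_0^c$. The weak Harnack inequality for
superharmonic functions gives
\begin{equation}\label{eq:solid}
 B(x,10r)\subset S:=\{\psi\ge c_*\}
\end{equation}
for an absolute constant $c_*>0$. By the Green bound,
$\{\psi>c_*/2\}\subset B(x_*,k)$ with $k=Cn$. The function
$(2\psi/c_*-1)_+\wedge1$ has energy at most $C/\kappa(k)$, and it
verifies assumption~(a) for this $S$ and $D=D_0\cap B(x_*,k)$.

Finally, $\psi$ drops by at least $1/2$ along a self-avoiding path of at
most $Ck^3$ edges. Hence $cn^{-3}\le4nR^{-\gamma}$, and
$n\ge R^{\gamma/5}$.

\subsection{An initial family of lineages}

Let $Z_0=\lceil Q^{12C_1}\rceil$ and $K=R^{\gamma^2/100}$. For an
integer $r$, put $m(r)=\lfloor r(k/r)^{\gamma/2}\rfloor$. Say that a
lineage is \emph{$(r,\lambda)$-high} if, for each of its vertices $x$,
the box $B(x,10(r-1))$ lies in $S$ and the mean of $\psi$ on $B(x,r-1)$
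is at least $\lambda$.

\begin{lemma}\label{lem:initial}
There are an integer $r_1$ with $K\le k/r_1\le Z_0^{13}$ and a
probability measure $\pi_1$ on $(r_1,0.9)$-high lineages with $m(r_1)$
steps. Its atoms are at least $R^{-10}$, and
$\pi_1(p\in B(x,\rho))\le C\rho/k$ for all $x$ and all $\rho\ge m(r_1)$.
\end{lemma}

\begin{proof}
If $n<Z_0^{12}$, take $r_1=1$. Choose a vertex according to an $n$-piece
at $x_*$ along $\Gamma_*$, and follow its ancestors for $m=m(1)$ steps.
With probability at least $1/2$, the energy of $\psi$ within distance
$m$ of this vertex is at most $CmR^{-\gamma}$. Then $\psi$ varies by at
most $CmR^{-\gamma/2}<0.1$ along the lineage. Conditioning on this event
gives $\pi_1$. From now on assume $n\ge Z_0^{12}$.

\emph{A measure of small density.}
Let $z\in\Gamma_*$ be at distance $\lfloor n/2\rfloor$ from $x_*$, and
let $\ell=\lfloor n/10\rfloor$. On $B(z,3\ell)$, the function
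$w=(g_T(x_*,\cdot)/\kappa(n)-1/2)_+$ is subharmonic and bounded by $C$.
It is at least $1/2$ on an $\ell$-piece at $z$.

Consider the spheres about $z$ with radii in $[\ell,2\ell)$. Suppose
that at least half of them contain at most $q$ points of $\supp w$.
Take a radial cutoff $\chi$ which decreases only between these spheres
and the next ones. By~\eqref{eq:dual} and~\eqref{eq:cacc},
\[
 1/4\le Ch\kappa(n)\,\cE_T(w\chi)\le Ch\kappa(n)\,q/n .
\]
So at least half of the spheres contain $n^2Q^{-3/2}$ points of
$\supp w$ or more. Choose one of them uniformly, and then one of these
points uniformly. The resulting law $\mu_*$ is supported on
$\{\psi=1\}\cap B(x_*,n)$, and
\begin{equation}\label{eq:mustar}
 \mu_*(x)\le Q^2/n^3,\qquad \mu_*(B(x,\rho))\le C(1+\rho)/n .
\end{equation}

\emph{Most ancestral lines are deep.}
Consider the scales $m=2^iZ_0\le nZ_0^{-10}$, and put $k_m=mZ_0^5$.
Call $x\in\Omega_T\cap B(x_*,n)$ \emph{$m$-good} if two conditions hold.
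Its distance from $D_0^c$ exceeds $k_m$. Its ancestors from generation
$m$ on are $(m/Z_0)$-deep as long as they stay in $B(x,10m)$.

At most $Cn^2k_m\le n^3/Q^3$ vertices fail the first condition. Suppose
that more than $n^3/Q^3$ fail only the second. Then at least
$ck_m^3/Q^3$ of these lie within distance $k_m/4$ of one of them, say
$z'$. Let $\pi$ be uniform on the lineages of $m$ steps ending at these
vertices. Apply Proposition~\ref{prop:thick} in $B(z',k_m)$, with the
set $\Omega_T\cap B(z',k_m/2)$ in place of $S$, and with
\[
 s=3,\qquad Y=Q^4,\qquad Z=Z_0,\qquad r=r'=m/Z_0,\qquad m'=20m .
\]
Assumption~(a) holds with a linear cutoff. The left sides
of~\eqref{eq:c2} and~\eqref{eq:c3} are at most $CZ_0^{-9}$ and
$CZ_0^{-3}$. We fix $C_0$ so that
\begin{equation}\label{eq:bsize}
 b_-\ge2Q^3Z_0^{13},
\end{equation}
which gives~\eqref{eq:c1}. The conclusion of the proposition contradicts
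the failure of the second condition.

By~\eqref{eq:mustar} and Markov's inequality, outside a set of
$\mu_*$-measure $Ch/Q$, the vertex $x$ is $m$-good and satisfies
\[
 \cE_T(\psi;B(x,20m))\le Q^3m^3/n^2
\]
at every scale $m$. For such $x$, Cauchy--Schwarz shows that $\psi$
varies by at most $1/Z_0$ over the first $Z_0$ generations. At each
scale, Lemma~\ref{lem:tube} shows that spread averages of $\psi$ along
the deep ancestors vary by at most
$(Ch^2Q^3Z_0^7m^2/n^2)^{1/2}\le1/Z_0$. Consecutive scales share the
ancestor of generation $2m$. Thus all these averages are at least $0.9$.

\emph{The family.}
Let $m_0$ be the largest scale and $r_1=m_0/Z_0$. Choose $x$ from
$\mu_*$ conditioned on the preceding properties. Choose $j$ uniformly
among the integers in $[3m_0,6m_0]$. Starting at the first ancestor of
$x$ at distance $j$, go back $m(r_1)\le m_0$ further generations. This
lineage is $(r_1,0.9)$-high by~\eqref{eq:solid}. For $\rho\ge m(r_1)$,
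its base lies in a given box of radius $\rho$ with probability at most
\[
 C\,\frac{m_0+\rho}{n}\,\min\Bigl\{1,\frac{\rho}{m_0}\Bigr\}
 \le\frac{C\rho}{k}. \qedhere
\]
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{lem:ball}
There are an integer $M\in[k/K^2,k/K]$ and a vertex $y$ such that
$B(y,5M)\subset S$ and $L_T(y)\ge100\,b_-HM$.
\end{lemma}

\begin{proof}
Take $s=1$, $Y=H$ and $Z=H^{4C_1/\gamma^2}\le R^{4C_1\gamma^4}$. Define
$m_j=m(r_j)$ and $r_{j+1}=\lfloor m_j/Z\rfloor$ as long as
$k/r_j\ge K$. For these indices,
\[
 r_{j+1}\ge100r_j,\qquad k/r_{j+1}\ge(k/r_j)^{1/2}.
\]
In particular there are at most $h$ of them.

The parameters $(r,m,r',m')=(r_j,m_j,r_{j+1},m_{j+1})$ satisfy
\eqref{eq:c1}--\eqref{eq:c3} when $\gamma_0$ is small. Indeed,
\eqref{eq:c1} follows from~\eqref{eq:bsize} and $r'\le k/\sqrt K$. The
left side of~\eqref{eq:c2} is at most $2K^{-\gamma/4}$. That
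of~\eqref{eq:c3} is at most $(k/r_j)^{4\gamma}\le R^{C\gamma^2}$.

Starting from a lineage of law $\pi_1$, define its $(j+1)$th segment by
going back $m_{j+1}$ generations from the base of its $j$th segment.
The base of the $j$th segment is within distance $2m_j$ of the first
base. It therefore lies in a given box of radius $\rho\ge m_j$ with
probability at most $C\rho/k$. We claim that the $j$th segment exists and
is $(r_j,0.9-jh^{-2})$-high with probability at least $1-2jh^{-2}$.

Assume this for $j$. Among the high segments, those which fail the
conclusion of Proposition~\ref{prop:thick} have weight less than
$h^{-2}$. Otherwise we could apply the proposition to the law
conditioned on them. Discarding a further weight $h^{-2}$, we may assume
\[
 \cE_T(\psi;B(p,2m_{j+1}))\le Ch^2m_{j+1}R^{-\gamma}.
\]
For the remaining segments, the next $m_{j+1}$ ancestors are
$r_{j+1}$-deep. By Lemma~\ref{lem:tube} and~\eqref{eq:c3}, spread
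averages of $\psi$ along them differ from its mean on $B(p,r_j-1)$ by at
most $(Ch^4/Z)^{1/2}\le h^{-2}$. Now~\eqref{eq:solid} applies. In
particular the ancestral line does not end at the origin, and the claim
follows for $j+1$.

Let $j$ be the last index with $k/r_j\ge K$, and put $M=r_j$. Then
$k/M\le K^2$. Proposition~\ref{prop:thick}, applied to the high $j$th
segments, provides $y$.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Take $y$ and $M$ from Lemma~\ref{lem:ball}, and work in
$D=D_0\cap B(x_*,k)$. Let $t_0$ be the first time with
$L_{t_0}(y)=b_-HM$. Then $y$ is $M$-deep at time $t_0$, and
$L^*_T(y)-L^*_{t_0}(y)\ge b_-M$ by~\eqref{eq:clock}.

Let $\nu$ be uniform on $B(y,M)$, so that $g_t\nu\le A:=C\kappa(M)$.
The Harnack inequality and~\eqref{eq:dom} give
\[
 v_t\ge c\,v_t(y)\,g_t\nu/A,\qquad t_0\le t\le T .
\]
Divide $[t_0,T]$ into $N=\lceil K^{8/\gamma}\rceil$ windows with equal
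increments of $L^*(y)$. On one of them, $[t_1,t_2]$, the energy
$I_t(\nu)$ decreases by at most $A/N$. Let $u=g_{t_2}\nu/A$, and let
$u'$ be the average of $g_t\nu/A$ over the window with respect to
$dL_t^*(y)$. Since $\nu$ is supported on $S$, \eqref{eq:dual} gives
\[
 \nu(u)\ge c\kappa(k)/A\ge4\delta,\qquad
 \cE_{t_2}(u)\le1/A,\qquad \cE_{t_1}(u-u')\le1/(AN),
\]
where $\delta=cK^{-2}$.

We apply Lemma~\ref{lem:wave} with $r=r'=\lfloor M/(NK^3)\rfloor$ and
$m'=2k+1$. Note that $r\ge1$ and $k/r\le2NK^5\le Z_0^{13}$. The path
follows the ancestors of $y$ up to the first one, $x$, outside $D$. The
measure $\nu_0$ is uniform on $B(y,r-1)$.

If $u'\ge\delta$ at a vertex, then $L^*_{t_2}\ge c\delta b_-M/N$ there,
which implies~(i). Every $r$-spread measure $\nu'$ on $\Omega_{t_1}$
satisfies
\[
 \nu'(|u-u'|)^2\le\frac{Ch\kappa(r)}{AN}\le ChK^3N^{-\gamma}\le\delta^2,
\]
which is~(ii). Finally $1/A\le2MR^{-\gamma}$, so
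\[
 \frac{h^2(m'/r)^6}{Ar\delta^2}\le Ch^2N^7K^{37}R^{-\gamma}
 \le R^{-\gamma/3}.
\]
This gives the energy bound in~(iii). By Lemma~\ref{lem:tube} in the
filled box around $y$, it also gives $\nu_0(u)\ge3\delta$.

Hence $u$ has mean at least $2\delta$ on every straight segment of $r$
points through $x$. One such segment lies in $D^c$, where $u=0$. This is
a contradiction.
\end{proof}

\section{Recurrence and the limit shape}\label{sec:shape}

Let $r$ be large. Choose a power of two $R\le Cr$ such that
$10r\cB\subset[-R/2,R/2]^3$. Put
\[
 \gamma_1=h^{-1/7},\qquad\gamma=h^{-1/50},\qquad
 Q_1=R^{3\gamma_1},\qquad Q=R^{3\gamma},
\]
\[
 R_0=\lfloor RQ_1^{-10}\rfloor,\qquad R_1=\lfloor R_0Q_1^5\rfloor .
\]
With the notation~\eqref{eq:notation}, we have $b_+/b_-=Q_1^{o(1)}$, and
$b_-$ exceeds every fixed power of $Q$. Theorem~\ref{thm:green} applies
to $D=B_R\setminus B_{R_0}$ with exponent $\gamma$, because
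$\gamma^6h=h^{0.88}$ is much larger than $\log Q_1\le3h^{6/7}$. It also
applies to $D_1=B_{4R_0}\setminus B_{\lfloor R_0/4\rfloor}$ with exponent
$\gamma_1$. So $D$ and $D_1$ are regular at all times, with constants $Q$
and $Q_1$ respectively. From now on $v_t$ refers to $D$.

Let $J_t(x)$ be the number of jumps from $x$ up to time $t$.
By~\eqref{eq:weights}, its compensator differs from $6L_t(x)$ by at most
$60hb_+$. The exponential martingales with parameters $\pm1/h$ show
that, with probability at least $1-R^{-3}$,
\begin{equation}\label{eq:jumps}
 |J_t(x)-6L_t(x)|\le CL_t(x)/h+Ch^2b_+,\qquad x\in B_R,\ t\ge0 .
\end{equation}

We assume these estimates, together with~\eqref{eq:weights},
Lemma~\ref{lem:fill} and~\eqref{eq:clock}. Their failure probabilities
are summable over dyadic $R$, uniformly in $\beta$. The law of
$(\xi_e)$ does not depend on $\beta$ either. It therefore suffices to
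deduce~\eqref{eq:shape} and~\eqref{eq:profile} from these estimates
and~\eqref{eq:fpp}. We write $b=b(r)$, and note that both $b_+$ and
$b(R/h)$ are $(1+o(1))b$. All error terms are uniform in $\beta$.

\subsection{A common rate for the local times}

Let $t_*$ and $\zeta$ be the exit times from $B_{R_1}$ and $B_{R/2}$.
They are almost surely finite.

\begin{lemma}\label{lem:core}
At time $t_*$ the box of radius $R_0Q_1^2$ about the origin is filled,
and $\max_xL_{t_*}(x)=o(br)$.
\end{lemma}

\begin{proof}
The vertex $X_{t_*}$ has uncrossed edges, so the second assertion
follows from Lemma~\ref{lem:fill}.

For the first, take the lineage of $\lfloor R_1/2\rfloor$ steps ending
at $X_{t_*}$. By~\eqref{eq:weights}, \eqref{eq:drive}
and~\eqref{eq:clock}, it has $\cA^*_{t_*}\ge cb_-R_1$. Before time
$\zeta$, the function $v_t$ is harmonic on all of
$\Omega_t\setminus B_{R_0}$. Its value at the tip is thus at most its
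maximum on $\{|x|=2R_0\}$.

Let $U=\{R_0<|x|<3R_0\}$, and let $d(x)$ be the distance to $U^c$. If
$x$ maximizes $v_t(x)d(x)^3$, then $v_t\le8v_t(x)$ on $B(x,d(x)/2)$.
Inequality~\eqref{eq:mean}, used in $D_1$, gives
$v_t(x)d(x)^3\le CQ_1h\sum_Uv_t$. Consequently
\[
 cb_-R_1\le CQ_1hR_0^{-3}\sum_{y\in U\cap\Omega_{t_*}}L^*_{t_*}(y).
\]
By~\eqref{eq:clock}, some $y\in U$ has
$L_{t_*}(y)\ge cb_-R_1/(Q_1h)\ge b_+h^2R_0Q_1^3$. Now apply
Lemma~\ref{lem:fill}.
\end{proof}

Let $t_*\le t<\zeta$. For $\rho>R_0$, the extrema of $v_t$ on
$\{|x|\ge\rho\}$ are attained on $\{|x|=\rho\}$. By the Harnack
inequality in the filled box, they are comparable when $\rho=2R_0$.
Their difference then decreases by a fixed factor each time $\rho$
doubles, up to $R_0Q_1$. Fix $x_0$ with $|x_0|=\lceil R_0Q_1\rceil$. We
obtain
\begin{equation}\label{eq:common}
 v_t(x)=(1+o(1))\,v_t(x_0),\qquad x\in\Omega_t,\ |x|\ge|x_0| .
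\end{equation}
Define $\ell(t)=b^{-1}\int_{t_*}^tv_s(x_0)\,ds$, with $\ell(t)=0$ for
$t\le t_*$. After time $t_*$, estimate~\eqref{eq:common} applies to
every visited vertex with an uncrossed edge.

\subsection{Comparison with first-passage percolation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_*<t_x<\zeta$. Consider the lineage which ends at $x$ and starts
at its most recent ancestor in $\Omega_{t_*}$. For this lineage,
$\cA_{t_x}=\sum b_e\xi_e$. By~\eqref{eq:weights}, the error
in~\eqref{eq:clock} is $o(\cA_{t_x})+o(br)$. Lemma~\ref{lem:core}
and~\eqref{eq:common} therefore give
\[
 b\,\ell(t_x)=(1+o(1))\sum_eb_e\xi_e+o(br).
\]
Keep only the edges after the last visit of the lineage to $B_{R/h}$.
Their weights $\xi_e$ add up to at least $\cT(x)-\max_{B_{R/h}}\cT$.
By~\eqref{eq:fpp},
\begin{equation}\label{eq:outer}
 \ell(t_x)\ge\|x\|_*-o(r).
\end{equation}
This also holds when $t_x\le t_*$.

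Conversely, let $\|x\|_*\le5r$ with $x\notin\Omega_{t_*}$. Take a
self-avoiding path from $0$ to $x$ of weight at most $\cT(x)+1$. It
stays in $B_{R/2}$ by~\eqref{eq:fpp}, and it has $O(r)$ steps
by~\eqref{eq:weights}. Start it at its last vertex in $\Omega_{t_*}$.
Then~\eqref{eq:drive}, \eqref{eq:clock} and~\eqref{eq:common} give
\begin{equation}\label{eq:inner}
 \ell(t_x\wedge\zeta)\le\|x\|_*+o(r).
\end{equation}

By~\eqref{eq:outer}, the continuous function $\ell$ exceeds $2r$ before
time $\zeta$. Let $t$ be any time with $\ell(t)\le2r$. The last two
estimates show that
\[
 \{x\in\Z^3:\|x\|_*\le\ell(t)-o(r)\}\subseteq\Omega_t
 \subseteq\{x:\|x\|_*\le\ell(t)+o(r)\}.
\]
For a visited vertex with $|x|\ge|x_0|$, apply~\eqref{eq:clock} to the
path reduced to $x$. This gives $L_t(x)=b(\ell(t)-\ell(t_x))+o(br)$.
For $|x|<|x_0|$, use~\eqref{eq:fill} in $B_{R_1}$ and the difference
estimate for $\Pi$. This gives $L_t(x)=L_t(x_0)+o(br)$. Together
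with~\eqref{eq:jumps}, we obtain, uniformly in $x$,
\[
 J_t(x)=6b\,(\ell(t)-\|x\|_*)_++o(br).
\]
Summing over $x\in B_{R/2}$, the total number of jumps by time $t$ is
\[
 \tfrac32|\cB|\,b\,\ell(t)^4+o(br^4).
\]
Now take $r=r_n$. The $n$th jump occurs at a time $t$ with
$\ell(t)=(1+o(1))r_n$. This proves~\eqref{eq:shape}
and~\eqref{eq:profile}.

For fixed $\beta$ we have $r_n\to\infty$. Since $\eps$ is arbitrary,
almost surely $N_n(x)\sim6b(r_n)r_n\to\infty$ for every $x\in\Z^3$.
\end{proof}

\end{document}
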